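\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{conjecture}{Conjecture}
\newcommand{\C}{\mathcal{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{On tangencies among $1$-intersecting curves\\ and a conjecture of Pach}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider $n$ Jordan arcs in the plane, no three through a common point. Ackerman and Keszegh proved that there are $O(n^{5/3})$ tangent pairs if every two arcs meet at most once, and $O(n^{3/2})$ if every two meet exactly once. Pach conjectured a linear bound in the second case. We show that the maximum in the first case is $\Theta(n^{4/3})$. In the second case we disprove the conjecture by constructing families with $\Omega(n\log n/\log\log n)$ tangencies, and we prove an upper bound of $O_\eps(n^{1+\eps})$ for every $\eps>0$. We also disprove a conjecture of Ackerman and Keszegh on bi-infinite $x$-monotone curves.
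\end{abstract}

\section{Introduction}

A number of extremal questions in combinatorial geometry are questions about touching curves. Unit distances are tangencies between congruent circles, and the size of the event queue in a line sweep is governed by pairs of segments that can be deformed to touch~\cite{PS91}. Unrestricted curves may touch quadratically many times, so one usually limits the number of points that two curves can share. We study the strictest such limit.

A \emph{curve} is a Jordan arc in the plane, and we always assume that no three curves pass through one point. A family is \emph{$k$-intersecting} if any two of its curves share at most $k$ points, and \emph{precisely $1$-intersecting} if any two share exactly one. Two curves are \emph{tangent}, or \emph{touch}, if they share a single point and do not cross there.

\begin{conjecture}[Pach, see~\cite{AK26}]\label{conj}
A precisely $1$-intersecting family of $n$ curves has $O(n)$ tangencies.
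\end{conjecture}

This is known when the endpoints lie in a bounded number of faces of the arrangement~\cite{GHK}, and when the curves are $x$-monotone~\cite{AK24}. If disjoint pairs are allowed, then point-line incidences give $\Omega(n^{4/3})$ tangencies, even for $x$-monotone curves that start on a common vertical line~\cite{PS91,AK26}. The best general upper bounds are due to Ackerman and Keszegh, who improved the bound $O(n^{7/4})$ of Keszegh and P\'alv\"olgyi~\cite{KP}.

\begin{theorem}[\cite{AK26}]
A $1$-intersecting family of $n$ curves has $O(n^{5/3})$ tangencies, and a precisely $1$-intersecting one has $O(n^{3/2})$.
\end{theorem}

We replace the first bound by the optimal one, in a form that takes the number of crossings into account.

\begin{theorem}\label{thm:main}
A $1$-intersecting family of $n$ curves with $X$ crossings has $O(n+n^{2/3}X^{1/3})$ tangencies. In particular, the maximum number of tangencies among $n$ $1$-intersecting curves is $\Theta(n^{4/3})$.
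\end{theorem}

Far-apart copies of the incidence construction show that the dependence on $X$ is also optimal. The theorem is new even for $x$-monotone curves, where the best bound was $O(n^{4/3}(\log n)^{1/3})$~\cite{AK26}. By the translation in~\cite[Section 4]{AK26}, it also removes the logarithmic factor from the bound of Pach and Sharir~\cite{PS91} on disjoint vertically visible pairs of segments.

Conjecture~\ref{conj} turns out to be false, although its exponent is correct.

\begin{theorem}\label{thm:lower}
There are precisely $1$-intersecting families of $n$ curves with $\Omega(n\log n/\log\log n)$ tangencies.
\end{theorem}

\begin{theorem}\label{thm:upper}
For every $\eps>0$, a precisely $1$-intersecting family of $n$ curves has $O_\eps(n^{1+\eps})$ tangencies.
\end{theorem}

We do not determine the exact order of growth between these two bounds.

Ackerman and Keszegh~\cite[Section 4.4]{AK26} also conjectured that $n$ pairwise intersecting, $k$-intersecting, \emph{bi-infinite $x$-monotone} curves (graphs of continuous functions on $\mathbb R$) have $O_k(n)$ tangencies. This holds for $k=1$~\cite{AK26} and for pseudo-parabolas~\cite{lenses}. It fails by a polynomial factor for every $k\ge3$.

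\begin{theorem}\label{thm:three}
There are $3$-intersecting families of $n$ pairwise intersecting bi-infinite $x$-monotone curves with $\Omega(n^{4/3})$ tangencies.
\end{theorem}

\begin{table}[h]
\centering\small
\begin{tabular}{|l|c|c|}
\hline
 & previous bounds & this paper\\ \hline
arbitrary & $\Omega(n^{4/3})$, $O(n^{5/3})$ \cite{AK26} & $\Theta(n^{4/3})$\\ \hline
grounded & $\Omega(n^{4/3})$, $O(n^{3/2})$ \cite{AK26} & $\Theta(n^{4/3})$\\ \hline
$x$-monotone & $\Omega(n^{4/3})$, $O(n^{4/3}(\log n)^{1/3})$ \cite{AK26} & $\Theta(n^{4/3})$\\ \hline
both ends at infinity & $\Omega(n\log n)$, $O(n^{3/2})$ \cite{AK26,FS} & $\Theta(n\log n)$ (Lemma~\ref{lem:chords})\\ \hline
precisely $1$-intersecting & $\Omega(n)$, $O(n^{3/2})$ \cite{AK26} & $\Omega(n\log n/\log\log n)$, $O_\eps(n^{1+\eps})$\\ \hline
\end{tabular}
\caption{The maximum number of tangencies in a $1$-intersecting family of $n$ curves.}
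\end{table}

\paragraph{Related work.}
The plan of the proof of Theorem~\ref{thm:main}, to cut the plane into cells and treat long and short curves separately, comes from the $x$-monotone case~\cite{PS91,AK26}. Lemmas~\ref{lem:chords} and~\ref{lem:short} are non-monotone counterparts of lemmas in those papers. We obtain the cells from planar $r$-divisions. Suk and Zhou~\cite{SZ1,SZ2} used $r$-divisions in this way for incidence problems, and in~\cite{SZ2} they prove a cutting lemma for general curves and control the number of prescribed vertices on region boundaries. The variant that we need is derived below from the theorem of Klein, Mozes and Sommer~\cite{KMS}.

The recursion behind Theorem~\ref{thm:lower} is modelled on the point-box incidence construction of Basit, Chernikov, Starchenko, Tao and Tran~\cite{BCSTT}. The proof of Theorem~\ref{thm:upper} begins with a density argument of a kind used for ordered forests~\cite{KTTW}. Fuladi and Saghafian~\cite{FS} recently characterized the tangency graphs of precisely $1$-intersecting curves with both ends at infinity. Inequalities between crossings and tangencies for more general curves appear in~\cite{PRT,PT}.

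\paragraph{Organization.}
Section~\ref{sec:tools} sets up the cuttings. Theorem~\ref{thm:main} is proved in Section~\ref{sec:arbitrary}, Theorems~\ref{thm:lower} and~\ref{thm:upper} in Section~\ref{sec:precise}, and Theorem~\ref{thm:three} in Section~\ref{sec:three}.

\section{Notations and Tools}\label{sec:tools}

We work on the sphere. After prolonging some curves slightly, we may assume that no endpoint lies on another curve. The endpoints and intersection points of a $1$-intersecting family are the vertices of a simple plane graph, so by F\'ary's theorem we may take the curves to be polygonal. An oriented curve $c$ runs from $c^-$ to $c^+$. We write $c[p,q]$ for its part between $p$ and $q$, and abbreviate $c[c^-,p]$ and $c[p,c^+]$ to $c[-,p]$ and $c[p,+]$.

For curves in a closed disc we assume that only endpoints lie on the boundary circle. Such a curve is a \emph{chord} if both its endpoints are on the circle, and a \emph{ray} if exactly one is. Two chords in a $1$-intersecting family cross if and only if their endpoints alternate.

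A \emph{cutting} of a family is obtained by deleting finitely many tiny subarcs. Intersection points in the deleted subarcs are \emph{lost}. The remaining subcurves are the \emph{pieces}, and we may discard pieces without intersection points. The pieces are grouped into \emph{cells} so that intersecting pieces are in the same cell, and so that all the cut ends in a cell are incident to one face of the arrangement of that cell. Extend these ends, by disjoint arcs inside that face, to a small circle. The cell then becomes a family of curves in a disc, and the extensions carry no intersection points. A piece is \emph{short} if it contains an endpoint of its original curve. All other pieces become chords.

A \emph{region} of a plane graph is a subgraph formed by a set of edges. Its \emph{holes} are those of its faces that are not faces of the whole graph.

\begin{theorem}[\cite{KMS}]\label{thm:KMS}
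Let $H$ be a plane triangulation with $N$ vertices, and let $r\le N$ be larger than a suitable constant. The edges of $H$ can be covered by $O(N/r)$ regions, each having at most $r$ vertices, $O(1)$ holes, and $O(\sqrt r)$ \emph{boundary vertices}, that is, vertices shared with other regions. An edge in two regions lies on a hole of each of them.
\end{theorem}

Every boundary vertex of a region lies on one of its holes. Indeed, it is incident to an edge of another region, and this edge either lies on a hole or runs through one.

\begin{lemma}\label{lem:cut}
Let $\C$ be a $1$-intersecting family of $n$ curves with at most $n\Delta$ intersection points, where $\Delta\le n$ is a sufficiently large integer. Let $\sqrt\Delta\le s\le\Delta$ and $1\le h\le\Delta$. Then $\C$ has a cutting such that:
\begin{enumerate}
\item[(i)] $O(n\Delta/s)$ intersection points are lost;
\item[(ii)] there are $O(n\Delta/s^2)$ cells, each with $O(s)$ pieces, of which $O(s^2/\Delta)$ are short;
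\item[(iii)] $O(n+n\sqrt{h\Delta}/s)$ pieces contain one of the first $h$ or last $h$ intersection points of their own curve.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $G$ be the straight-line plane graph of the arrangement, with $\Delta$ dummy vertices added on the first edge and on the last edge of each curve. Let $Q$ be the set of at most $2nh$ intersection points mentioned in (iii), and put $\lambda=\lfloor\sqrt{\Delta/h}\rfloor$. Make $\lambda$ drawings $G_1,\dots,G_\lambda$ of $G$ by moving the vertices of $Q$ slightly and generically, keeping the other vertices fixed. A moved edge crosses only copies of itself and of adjacent moved edges. Hence the overlay of these drawings is a plane graph with $O(n\Delta+\lambda^2|Q|)=O(n\Delta)$ vertices. Each of these vertices, apart from the fixed ones, lies on at most two of the drawings.

Triangulate the overlay and apply Theorem~\ref{thm:KMS} with $r=s^2$. There are $O(n\Delta/s)$ boundary vertices in all, so some $G_i$ contains only $O(n\Delta/(s\lambda))$ boundary vertices that are not fixed. Regard $G_i$ as a drawing of $\C$. Cut the curves at all boundary vertices, and discard the pieces without intersection points. Each remaining piece lies in a unique region, and we group the pieces by region. Property (i) is clear. A region has $O(s)$ cut ends, and each of its short pieces contains $\Delta$ dummy vertices of its own, which gives (ii). The part of a curve between its first and its $h$-th intersection point contains no fixed vertex, and the same holds at the other end. This gives (iii).

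The cut ends in a group are incident to $O(1)$ faces of the arrangement of that group, and it remains to merge these faces. Let $F$ and $F'$ be two of them. Take a shortest sequence $F=F_0,c_1,F_1,\dots,c_t,F_t=F'$ in which the piece $c_i$ borders the faces $F_{i-1}$ and $F_i$. Intersecting pieces border a common face, so by minimality every piece meets or equals at most three of the $c_i$. A path that goes through $F_0$, alongside $c_1$, through $F_1$, and so on, can therefore be drawn to cross each piece at most six times. Cut the pieces at these crossings. With $O(1)$ such paths all cut ends become incident to one face. No further intersection point is lost, and each piece is split into $O(1)$ parts, so (i)--(iii) still hold.
\end{proof}

\section{Arbitrary $1$-intersecting curves}\label{sec:arbitrary}

\subsection{Curves in a disc}

\begin{lemma}\label{lem:chords}
Consider $m\ge2$ $1$-intersecting chords, of which $k$ are marked, and let $B\ge2$. Then $O(m+m\log_Bm+kB\log m)$ tangencies involve a marked chord. In particular, there are $O(m\log m)$ tangencies in total.
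\end{lemma}

\begin{proof}
Let $a$ and $b$ touch at $p$. Orient them so that their endpoints appear along the circle in the order $a^+<a^-<b^-<b^+$. The \emph{cusp} $K(p)$ is the region bounded by $a[-,p]$, $b[-,p]$ and the arc $I(p)=[a^-,b^-]$. The opposite cusp is bounded by $a[p,+]$, $b[p,+]$ and the arc from $b^+$ to $a^+$. The two cusps lie on the same side of $b$ and share only $p$. Thus no other chord that stays on $b$'s side of $a$ can visit both.

Suppose that $b'$ touches $a$, from the same side as $b$, at a point $q\in a[-,p]$. Then $b'$ avoids the opposite cusp, and at most one of its two halves leaves $K(p)$. So we may orient it with
\[a^-<b'^-<b^-\quad\text{and}\quad b'^-<b'^+<b^+.\]
In particular $I(q)=[a^-,b'^-]$ is a proper subarc of $I(p)$. The observation about cusps, applied at $q$, shows that $b$ avoids $K(q)$.

Suppose also that $a'$ touches $b$, from the same side as $a$, at $z\in b[-,p]$. Symmetrically, we may orient it with $a^-<a'^-<b^-$ and $a^+<a'^+<a'^-$, and then $I(z)=[a'^-,b^-]$. We claim that $b'^-<a'^-$. Otherwise $a'^+<a'^-<b'^-<b'^+$, so $a'$ and $b'$ do not cross. The subcurve $a'[-,z]$ starts in $K(q)$. It does not cross $a$, since its two ends are on the same side of $a$. Hence it stays in $K(q)$, which contradicts $z\in b$. If we place the $2m$ endpoints at unit spacing on the circle, the claim gives
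\begin{equation}\label{eq:cusp}
|I(q)|+|I(z)|\le |I(p)|.
\end{equation}

Each chord has four lists of tangencies, one for each choice of side and direction. Along a list, the lengths $|I(\cdot)|$ increase and stay between $1$ and $2m$. Let $p$ be a tangency of a marked chord $a$ with a chord $b$, oriented as above. At most $4m$ such points come first in the corresponding list of $a$ or of $b$. For any other, let $q$ and $z$ be the preceding points in these two lists. By~\eqref{eq:cusp}, either $|I(p)|\ge B|I(z)|$ or $|I(q)|\le(1-1/B)|I(p)|$. The first event happens at most $\log_B(2m)$ times in a list of $b$. The second happens at most $B\ln(2m)$ times in a list of $a$.
\end{proof}

\begin{lemma}\label{lem:short}
If a $1$-intersecting family in a disc consists of $m$ chords and $k$ other curves, then $O(m+k^2)$ tangencies involve one of the $k$ other curves.
\end{lemma}

\begin{proof}
Choose one open side of each chord and call it the \emph{cap}. By making two opposite choices, it suffices to count tangencies in which a non-chord touches a chord from outside its cap. We show that two non-chords $e$ and $f$ cannot touch the same five chords in this way.

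Suppose that they do. Cut $f$ at its common point with $e$, if there is one, and keep a part that touches three of these chords, $c_1,c_2,c_3$. Detach any tangencies among $c_1,c_2,c_3$, and shorten $e$ and $f$ so that they avoid the circle. Let $\sigma_i$ be the part of $c_i$ between $e$ and $f$. For $j\ne i$, both ends of $\sigma_i$ are outside the cap of $c_j$, so $\sigma_i$ avoids $c_j$ and its cap. The union $W$ of the three caps and the exterior of the disc is connected, avoids $e$, $f$ and the $\sigma_i$, and borders each $\sigma_i$. Thus $e,f,W$ and $\sigma_1,\sigma_2,\sigma_3$ give a $K_{3,3}$ minor in a plane graph, which is impossible.

If the chord $c$ has $d_c$ tangencies of the counted kind, then $\sum_c d_c\le m+\sum_c\binom{d_c}2\le m+4\binom k2$. The non-chords touch each other at most $\binom k2$ times.
\end{proof}

\subsection{The tight bound}

A single cutting would leave a logarithmic factor. We use a first cutting to discard the tangencies that are far from the ends of both curves, and a second one to count the others.

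\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $T$ be the number of tangencies and put $\Delta=\lceil (X+T)/n\rceil\le n$. We prove that $T=O(n\Delta^{1/3})$. This gives $T=O(n+n^{2/3}X^{1/3}+n^{2/3}T^{1/3})$, and the theorem follows. We may assume that $\Delta$ is large.

Apply Lemma~\ref{lem:cut} with $s=\Delta^{3/4}$. By Lemma~\ref{lem:chords}, $O(n\Delta^{1/4}\log\Delta)$ tangencies are lost or occur between two chords. Every other tangency lies on a short piece. A piece meets each other piece of its cell at most once. So such a tangency is among the first or last $h=O(\Delta^{3/4})$ intersection points on one of its curves.

Now apply Lemma~\ref{lem:cut} to the original family with this $h$ and with $s=\Delta^{2/3}$. This cutting loses $O(n\Delta^{1/3})$ points. It has $O(n\Delta^{-1/3})$ cells, each with $O(\Delta^{2/3})$ chords and $O(\Delta^{1/3})$ short pieces. By Lemma~\ref{lem:short}, $O(n\Delta^{1/3})$ tangencies involve a short piece. Mark the chords described in (iii); there are $O(n\Delta^{5/24})$ of them. Every tangency not yet counted involves a marked chord. Lemma~\ref{lem:chords} with $B=\Delta^{1/24}$, summed over the cells, bounds the number of these by
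\[O\bigl(n\Delta^{-1/3}\cdot\Delta^{2/3}+n\Delta^{5/24}\cdot\Delta^{1/24}\log\Delta\bigr)=O(n\Delta^{1/3}).\qedhere\]
\end{proof}

\section{Precisely $1$-intersecting curves}\label{sec:precise}

\subsection{A counterexample to Pach's conjecture}

Call a precisely $1$-intersecting family \emph{threaded} if each curve meets the $y$-axis in exactly one point, crosses it there, and meets no other curve there.

\begin{lemma}\label{lem:step}
If there is a threaded family with $N$ curves and $T$ tangencies, then for every $m\ge1$ there is one with $(m+1)N$ curves and $m(T+N)$ tangencies.
\end{lemma}

\begin{proof}
Number the curves $1,\dots,N$ from bottom to top along the axis, and split the family there into a left half and a right half. Place copies $1,\dots,m$ of the left half in disjoint boxes, stacked in this order from bottom to top, with their loose ends on the line $x=-3$. Place $m$ copies of the right half with their loose ends on $x=3$, stacked in the opposite order. Join loose end $p$ of left copy $t$ to loose end $p$ of right copy $t$ by an $x$-monotone \emph{wire} $(t,p)$. We prescribe the bottom-to-top order of the wires to be lexicographic with respect to the following keys:
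\[
\begin{array}{c|cccc}
x & -3 & [-2,1] & 2 & 3\\ \hline
\text{key} & (t,p) & (p,t) & (p,-t) & (-t,p)
\end{array}
\]
Over $[-3,-2]$ and $[2,3]$ the wires are segments in general position. Over $[-2,2]$ the $m$ wires with a given $p$ form a \emph{bundle}, which stays in a horizontal strip of its own. Choose disjoint intervals $J_1,\dots,J_N\subset(1,2)$. Bundle $p$ is horizontal except over $J_p$, where it reverses its order. There its wires are $m$ tangents to a convex parabolic arc $\pi_p$ that lies above them in the strip, and any two of them cross once.

Wires of the same copy never change order, so each copy keeps its own intersections and gains none. For $t<t'$, the wires $(t,p)$ and $(t',q)$ change order exactly once: over $[-3,-2]$ if $p>q$, over $J_p$ if $p=q$, and over $[2,3]$ if $p<q$. So these $mN$ curves are precisely $1$-intersecting.

For each $p$ we add a curve $a_p$. It starts by following $\pi_p$, where it touches the $m$ wires of bundle $p$. From the end of $\pi_p$ it goes straight up, crossing all the higher bundles. It then enters a corridor that leads left above everything drawn so far, down around all the left boxes, and right below them. Finally it leaves the corridor at some abscissa $u_p\in(-2,-1)$, goes straight up across all the lower bundles, and stops just below bundle $p$. Thus $a_p$ meets every old curve exactly once.

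Choose the $u_p$ distinct, so that the new curves are disjoint outside the corridor. Their order is at our disposal, and we choose it so that the two ends of the corridor list the new curves in opposite orders. Inside the corridor we can then make every two of them cross exactly once, away from the $y$-axis. Each $a_p$ crosses the axis once, in the upper part of the corridor. The resulting family is threaded and has $mT+mN$ tangencies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Start with a single curve and apply Lemma~\ref{lem:step} $m$ times with the same $m$. Each step replaces the ratio $\rho=T/N$ by $\frac m{m+1}(\rho+1)$. We end with $N=(m+1)^m$ curves and
\[\rho=m\Bigl(1-\Bigl(\frac m{m+1}\Bigr)^m\Bigr)\ge\frac m2 .\]
Given $n$, take the largest $m$ with $N\le n$, so that $m=\Omega(\log n/\log\log n)$. Any number of threaded families can be combined into one precisely $1$-intersecting family: stack their left and right halves in opposite orders and join them by segments. Combine $\lfloor n/N\rfloor$ copies of our family with enough single curves to reach $n$. This gives at least $nm/4$ tangencies.
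\end{proof}

\subsection{The upper bound: finding pencils}

The rest of this section proves Theorem~\ref{thm:upper}. We first show that a counterexample contains many \emph{pencils}, each made of a ray and a fixed number of pairwise crossing chords that it touches. We then classify the pencils by the way the curve of the ray continues. Finally we find two pencils of the same type on a common chord, and show that their curves cannot cross exactly once.

Suppose that the theorem fails for some $0<\eps<1$. Consider the values of $n$ at which the maximum number of tangencies, divided by $n^{1+\eps}$, sets a new record. They give arbitrarily large precisely $1$-intersecting families $\C$, with $n$ curves and $T\ge n^{1+\eps}$ tangencies, such that
\begin{equation}\label{eq:extremal}
\text{any set of at most $\delta n$ curves of $\C$ has at most $\delta^{1+\eps}T$ tangencies}\qquad(0<\delta\le1).
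\end{equation}
A \emph{selection} is a pair $(c,S)$ with $c\in\C$ and $S\subseteq\C$. It \emph{covers} the tangencies between $c$ and the members of $S$.

\begin{proposition}\label{prop:select}
Let $2\le b\le n$ and $L\ge1$. Suppose that at most $Ln$ selections use at most $Lb$ different sets, each of size at most $n/b$. Then they cover $O(Lb^{-\eps}T)$ tangencies.
\end{proposition}

\begin{proof}
For each $S$, divide the curves selecting $S$ into groups of size $\lfloor n/b\rfloor$ and possibly one smaller group. There are $O(Lb)$ groups. By~\eqref{eq:extremal}, a group and its set $S$ together have at most $(2/b)^{1+\eps}T$ tangencies.
\end{proof}

Let $d=330$. Let $K$ be such that every $4$-colouring of the pairs of a $K$-element set has a monochromatic subset of size $d$. Choose constants
\[r_1\ll b_1\ll r_2\ll b_2\ll\dots\ll r_5\ll b_5,\]
each sufficiently large in terms of $\eps$ and its predecessors, and let $n$ be large in terms of all of them.

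For each \emph{level} $u=1,\dots,5$, apply Lemma~\ref{lem:cut} with $\Delta=n$ and $s=n/r_u$. There are $O(r_u^2)$ cells, each with $O(n/r_u)$ pieces, of which $O(n/r_u^2)$ are short. A short piece contains fewer than half of the intersection points of its curve, so it is a ray. Cover the chord ends on the circle of each cell by $O(b_u)$ disjoint arcs, called \emph{sectors}, each containing at most $n/b_u$ ends.

To \emph{select a cell} is to select the set of curves with a ray in it. To \emph{select a sector} is to select the set of curves with a chord ending in it. By Proposition~\ref{prop:select}, $Ln$ selections of level-$u$ cells cover $O(Lr_u^{-2\eps}T)$ tangencies, and $Ln$ selections of level-$u$ sectors cover $O((L+r_u^2)b_u^{-\eps}T)$. In our applications these amounts are arbitrarily small fractions of $T$, and we call them \emph{negligible}.

At level $u$, Lemma~\ref{lem:chords} shows that $O(r_un\log n)=o(T)$ tangencies are lost or occur between two chords. Tangencies between two rays are covered by $2n$ selections of cells, so they are negligible. Hence at least $T/2$ tangencies occur between a ray and a chord at all five levels. For each of them, one of the two curves supplies the ray at three or more levels. So we can fix three levels, and $T/20$ tangencies in each of which the same curve supplies the ray at these three levels. We call the three levels, in increasing order, \emph{coarse}, \emph{medium} and \emph{fine}. The three rays through such a tangency contain the same endpoint of their curve, and we assign the tangency to this endpoint.

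A set of tangencies assigned to one endpoint is \emph{scattered} if, at each of the three levels, no two of the corresponding chords end in a common sector. For each endpoint, remove scattered sets of size $K$ for as long as possible. By considering a maximal scattered subset of the remainder, we see that the remainder is covered by selecting at most $2K$ sectors at each level. The remainders are therefore negligible, and we have obtained $\Omega(T)$ disjoint scattered sets of size $K$.

\begin{proposition}\label{prop:nine}
In a cell, fix nine disjoint sets, each consisting of one or two sectors. At most one ray touches nine pairwise non-crossing chords whose sets of end sectors are these nine sets.
\end{proposition}

\begin{proof}
Suppose that a ray $e$ touches such chords $c_1,\dots,c_9$, and that another ray $f$ touches $c_1',\dots,c_9'$. The sectors show that chords with different indices do not cross, and we detach any tangencies between them. Let $X_j$ be the union of $c_j$, $c_j'$ and their sectors. The sets $X_j$ are connected and pairwise disjoint.

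The sides of $c'_1,\dots,c'_9$ that do not contain $f$ are pairwise disjoint. If $e$ crosses $c_j'$, then $e$ has an endpoint in the $j$-th of these sides. So $e$ crosses at most two of the $c_j'$, and likewise $f$ crosses at most two of the $c_j$. This leaves five sets $X_j$ that both rays touch without crossing. Shorten the rays so that they avoid the circle, and cut $f$ at its common point with $e$, if any. One part of $f$ touches three of the five sets. This part, the ray $e$ and the exterior of the disc form a $K_{3,3}$ minor with these three sets, a contradiction.
\end{proof}

Thus only a bounded number of endpoints have a scattered set containing nine chords that are pairwise non-crossing at one level. We discard these endpoints and their $O(n)$ tangencies. Colour each pair in a remaining $K$-set by a level at which its chords do not cross, using the fourth colour if there is no such level. By the choice of $K$, the set contains $d$ tangencies whose chords cross pairwise at all three levels. We call one such $d$-set from each $K$-set a \emph{pencil}. There are $\Omega(T)$ pencils, with an absolute implied constant, and no two share a tangency.

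\subsection{The upper bound: classifying pencils}

For a pencil $p$, let $a_p\in\C$ be the curve that supplies its rays, oriented away from the assigned endpoint. The \emph{ray of $p$} will mean the coarse one. Walk counterclockwise around the coarse cell from the end of this ray. We meet one end of each of the $d$ coarse chords, and then the other ends in the same order. Denote the chords by $c_1(p),\dots,c_d(p)$ in this order, and orient each from its first end to its second.

The \emph{coarse colour} of $p$ consists of its coarse cell and the sequence of the $2d$ sectors just met. The \emph{medium piece} of $c_j(p)$ is the medium chord through its tangency with $a_p$, and the \emph{fine piece} is defined likewise. The \emph{medium colour} of $p$ consists of its coarse colour, its medium cell, and the sectors of the medium piece of $c_j(p)$ for each $j$.

Fix a coarse colour. A \emph{$j$-line} is a chord $c_j(p)$ of a pencil of this colour. Its \emph{upper} side is the side containing the part of the circle between the last sector and the first. One should picture the lines as running from left to right, with slopes increasing in $j$. The following facts come from the order of the sectors.
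\begin{enumerate}
\item[(F1)] For $k<j$, every $j$-line crosses every $k$-line. Before the crossing the $j$-line is below the $k$-line, and after it the $j$-line is above.
\item[(F2)] Take a $k$-line, an $i$-line and a $j$-line with $k<i<j$. If the $i$-line meets the $k$-line before the $j$-line, then the points that are respectively (above, below, above) them form the triangle bounded by the three lines, and no point is (below, above, below). Otherwise the two sign patterns exchange roles.
\item[(F3)] The ray of $p$ lies in the set $P(p)$ of points on or above all the lines $c_j(p)$. Its end on the circle is above every $j$-line with $1<j<d$.
\end{enumerate}
Every $c_i(p)$ has a point in $P(p)$. Hence, by (F2), the indices $j$ for which a given point is below $c_j(p)$ form an interval. Note also that a triangle is bounded by actual parts of curves of $\C$, and contains no extension added by the cutting.

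Call $p$ \emph{regular} if there are pencils $p'$ and $p''$, with the same medium colour and the same first line as $p$, such that the fine pieces of $p,p',p''$ on that line are distinct and occur in this order. For a given medium colour and first line, the irregular pencils use at most two fine pieces of the line. Let the curve of the line select the cells of these pieces. The number of selections is $Ln$, where $L$ depends only on the coarse and medium constants. They cover one tangency of each irregular pencil, so the number of irregular pencils is negligible.

For a regular pencil $p$, fix $p'$ and $p''$, and put $g_j(p)=c_j(p')$ and $g'_j(p)=c_j(p'')$ for $1<j<d$. We omit $p$ from the notation when it is clear.

\begin{proposition}\label{prop:near}
\begin{enumerate}
\item[(a)] $P(p)$ lies strictly above $g_j$ and $g_j'$.
\item[(b)] For $4\le j\le d-3$, every point of $g_j$ is below $c_{j-2}$ or $c_{j+2}$, and is above $g'_{j-1}$ or $g'_{j+1}$.
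\item[(c)] For $i\ne j$, the lines $g_j$ and $g'_j$ cross $c_i$ on its medium piece.
\end{enumerate}
\end{proposition}

\begin{proof}
The lines of each of $p,p',p''$ cross $c_1$ on the fine piece of that pencil. So the point $w=g_j\cap c_1$ is below $c_l$ and above $g_l'$ for every $l>1$. By (F1), before $w$ the line $g_j$ is below each $c_l$ with $l<j$, and above $g'_{j+1}$. After $w$ it is below each $c_l$ with $l>j$, and above $g'_{j-1}$. This proves (b) and shows that $g_j$ misses $P(p)$. The same argument shows that $g'_j$ misses $P(p)$, and (a) follows from (F3). Part (c) holds because $p,p',p''$ have the same medium colour.
\end{proof}

Let $J=\{6,12,\dots,324\}$. For $j\in J$, the curve of $\C$ containing $g_j$ differs from $a_p$, since it crosses $c_1$. Let $x_j$ be the common point of these two curves. Orient the curve containing $g_j$ as $g_j$ is oriented. Call $x_j$ \emph{late} if it comes after all crossings of $g_j$ with $l$-lines such that $|l-j|\ge3$, and \emph{early} if it comes before all of them.

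\begin{proposition}\label{prop:types}
Every regular pencil $p$ satisfies one of the following.
\begin{enumerate}
\item[(A)] There are $j_1<\dots<j_6$ in $J$ such that $x_{j_1},\dots,x_{j_6}$ are all late or all early, and appear along $a_p$ in this order or in the reverse order. In this case we put $i=j_3+3$.
\item[(B)] There are $1<k<i<j<d$ such that $a_p^+$ lies in the triangle $R(p)$ that is above $g'_k$, below $c_i$ and above $g'_j$. Moreover, $a_p$ crosses both $g'_k$ and $g'_j$ below $c_i$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that $x_j$ is neither late nor early. Then it lies on the line $g_j$ itself. By Proposition~\ref{prop:near}(b) there are three cases, and in each we choose a line $g$.
\begin{enumerate}
\item $x_j$ is above $c_{j-2}$ and below $c_{j+2}$. Let $g$ be an $l$-line, $|l-j|\ge3$, that crosses $g_j$ after $x_j$.
\item $x_j$ is below $c_{j-2}$ and above $c_{j+2}$. Let $g$ be such a line that crosses $g_j$ before $x_j$.
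\item $x_j$ is below both. Let $g$ be one of $g'_{j\pm1}$ such that $x_j$ is above $g$.
\end{enumerate}
By (F1) and (F2), in each case $x_j$ is inside the triangle bounded by $c_{j-2}$, $c_{j+2}$ and $g$. The curve $a_p$ starts in $P(p)$, which is outside this triangle. It crosses neither $c_{j-2}$ nor $c_{j+2}$, and it meets $g$ at most once. So it enters the triangle through $g$ and ends inside.

In the first two cases $a_p^+$ is below exactly one of $c_{j-2}$ and $c_{j+2}$. By the interval property, this happens for at most two $j\in J$. Suppose that the third case occurs for two indices $j'<j''$. Let $g'_k$ and $g'_j$ be the two chosen lines, and let $i=j'+2$. Then $a_p^+$ lies in $R(p)$. The part of $a_p$ inside either of the two triangles does not cross $c_i$, so both entry points are below $c_i$. Thus (B) holds.

Otherwise at least $51$ of the $54$ points $x_j$ are late or early, and $26$ of them are of the same kind. The Erd\H{o}s--Szekeres theorem on monotone subsequences gives (A).
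\end{proof}

The \emph{type} of a regular pencil records its coarse colour, an alternative that it satisfies, and the indices in that alternative. In case (A) it also records whether the points are late or early, and their order. The number of types depends only on the coarse constants.

For each type and each coarse chord $c$, consider the pencils of this type with $c_i=c$. If they use at most four medium pieces of $c$, let the curve of $c$ select the cells of these pieces. As before, the number of pencils covered in this way is negligible. Hence there are five pencils of one type, with a common line $c=c_i$, whose medium pieces on $c$ are distinct. Their curves $a_p$ are distinct, since they touch $c$ at different points. Five curves cannot touch pairwise, because $K_5$ is not planar. So there are two of these pencils, $p$ and $q$, such that $a_p$ and $a_q$ cross. We name them so that the medium piece of $p$ precedes that of $q$ on $c$.

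\subsection{The upper bound: the contradiction}

Let $t_p$ and $t_q$ be the points where $a_p$ and $a_q$ touch $c$. Call an index \emph{small} if it lies strictly between $1$ and $i$, and \emph{large} if it lies strictly between $i$ and $d$.

Let $g$ be $g_j(p)$ or $g'_j(p)$ with $j$ large. By Proposition~\ref{prop:near}(c), $g$ crosses $c$ before $t_q$, so $t_q$ is below $g$. Now (F3) gives the first of the following statements, and the second is symmetric.
\begin{enumerate}
\item[(G1)] If $j$ is large and $g\in\{g_j(p),g_j'(p)\}$, then the ray of $q$ crosses $g$ after $t_q$, at a point above $c$ and $c_d(q)$. Up to that point it stays in the closed triangle above $c$, below $g$ and above $c_d(q)$.
\item[(G2)] If $k$ is small and $g\in\{g_k(q),g_k'(q)\}$, then the ray of $p$ crosses $g$ after $t_p$, at a point above $c$ and $c_1(p)$. Up to that point it stays in the closed triangle above $c_1(p)$, below $g$ and above $c$.
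\end{enumerate}

\paragraph{Case (B).}
The line $g'_j(p)$ crosses $c$ before $g'_k(q)$ does. By (F2), no point is below $c$ and above both of them, so $R(p)$ and $R(q)$ are disjoint. The curve $a_q$ does not cross $c$, and by (G1) it meets $g_j'(p)$ only above $c$. So it crosses the boundary of $R(p)$ at most once. Both its endpoints are outside $R(p)$, and therefore it never enters $R(p)$. Likewise $a_p$ never enters $R(q)$.

By Proposition~\ref{prop:near}(a), $t_p$ is on the boundary of $R(p)$. Close up $a_p[t_p,+]$ by an arc through $R(p)$, and close up $a_q[t_q,+]$ by an arc through $R(q)$. Two closed curves cannot cross exactly once. Hence the crossing of $a_p$ and $a_q$ lies on $a_p[-,t_p]$ or on $a_q[-,t_q]$. By symmetry, assume the former.

By (G2), $a_q$ then enters the triangle above $c_1(p)$, below $g'_k(q)$ and above $c$. It does not cross $c$, and it meets $g_k'(q)$ only below $c$. So it crosses the boundary of this triangle at most once, and it has an endpoint inside. But $a_q^-$ is above $g'_k(q)$ by Proposition~\ref{prop:near}(a), and $a_q^+$ is below $c$. This is a contradiction.

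\paragraph{Case (A).}
A reflection reverses the lines and the order of the indices, and exchanges $p$ with $q$ and early with late. It preserves (F1)--(F3), (G1), (G2) and parts (a) and (c) of Proposition~\ref{prop:near}, which are all that we use below. So we may assume that the points are late. Write $x_j$ for the points defined by $p$, and $y_k$ for those defined by $q$. Below, $j$ and $k$ are distinct members of $\{j_1,\dots,j_6\}$.

First we show that, for large $j$, the point $y_k$ comes on $a_q$ after the crossing with $g_j(p)$. Otherwise $y_k$ lies both in $P(q)$ and in the triangle of (G1). The line $g_k(q)$ misses $P(q)$. The rest of its curve starts outside the triangle and cannot enter it, because $g_k(q)$ already contains the intersections of that curve with the three bounding curves. This proves the assertion. In particular, every $y_k$ comes after $t_q$. Symmetrically, every $x_j$ comes after $t_p$.

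Follow the curve containing $g_j(p)$ from its crossing with $c$ to $x_j$, and call this subcurve $\gamma_j$. Together with $a_p[t_p,x_j]$ and a part of the medium piece of $p$ on $c$, it forms a closed curve. Define $\gamma'_k$ and a second closed curve in the same way from $q$ and $y_k$. The part of either closed curve on $c$ does not meet the other closed curve. Define the following crossing numbers, each equal to $0$ or $1$:
\[
\begin{array}{ll}
\alpha(j,k):\ a_p[t_p,x_j]\text{ with }a_q[t_q,y_k], & \beta(j,k):\ \gamma_j\text{ with }\gamma'_k,\\[2pt]
\mu(j,k):\ \gamma_j\text{ with }a_q[t_q,y_k], & \nu(j,k):\ a_p[t_p,x_j]\text{ with }\gamma'_k.
\end{array}
\]
Two closed curves cross an even number of times, so
\begin{equation}\label{eq:parity}
\alpha+\beta+\mu+\nu\ \text{ is even.}
\end{equation}
Several of these numbers are already determined.
\begin{itemize}
\item If $j$ is large, then $\mu=1$. By (G1), $a_q$ crosses $g_j(p)$ between the crossings of $g_j(p)$ with $c$ and with $c_d(q)$. This point is on $\gamma_j$ since $x_j$ is late, and we have seen that it is on $a_q[t_q,y_k]$.
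\item If $k$ is small, then $\nu=0$. By (G2), $a_p$ meets $g_k(q)$ above $c$, which is before $\gamma'_k$ begins.
\item $\beta=1$ exactly when $i<j<k$ or $k<j<i$. Since $x_j$ and $y_k$ are late, $\beta=1$ if and only if $g_j(p)$ and $g_k(q)$ cross after each has crossed $c$. This is impossible when one index is small and the other is large. The point $c\cap g_k(q)$ is below $g_j(p)$ for large $j$ and above it for small $j$, so (F1) settles the remaining cases.
\end{itemize}
We now abbreviate the pair $(j_u,j_v)$ to $(u,v)$. Thus $1,2,3$ stand for small indices and $4,5,6$ for large ones. By~\eqref{eq:parity}, $\alpha(4,3)=1$. We also use the fact that lengthening a subcurve keeps its crossings.

Suppose that the six points appear in increasing order of index along $a_p$, and hence also along $a_q$. Then $\alpha(4,5)=\alpha(6,5)=1$. For $(4,5)$ we have $\beta=\mu=1$, so $\nu(4,5)=1$, and therefore $\nu(6,5)=1$. For $(6,5)$ the four numbers are now $1,0,1,1$, which contradicts~\eqref{eq:parity}.

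Suppose instead that they appear in decreasing order. Then $\alpha(2,3)=\alpha(2,1)=1$. For $(2,3)$ we have $\beta=\nu=0$, so $\mu(2,3)=1$, and therefore $\mu(2,1)=1$. For $(2,1)$ the four numbers are $1,1,1,0$, which again contradicts~\eqref{eq:parity}.

This completes the proof of Theorem~\ref{thm:upper}.\qed

\section{Bi-infinite $3$-intersecting $x$-monotone curves}\label{sec:three}

The construction places a point-line configuration next to its dual. A point and a line that are not incident then meet in exactly one of the two pictures.

\begin{proof}[Proof of Theorem~\ref{thm:three}]
Take $n$ points and lines in total, with $\Omega(n^{4/3})$ incidences. After a projective transformation, the points $p=(u,v)$ have distinct abscissas, and the lines $\ell\colon y=sx-b$ have distinct slopes. Put $D(p,\ell)=v-su+b$, which vanishes exactly for incident pairs. Let $\eta>0$ be smaller than every positive value of $D$. We give each point and each line a left graph and a right graph:
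\[
\begin{array}{c|cc}
 & \text{left} & \text{right}\\ \hline
p & v+(x-u)^2/4 & ux-v+u^2\\
\ell & sx-b-s^2 & b-\eta-(x-s)^2/4
\end{array}
\]
The function of $p$ minus the function of $\ell$ equals
\[\Bigl(\frac{x-u}2-s\Bigr)^2+D\ \text{ on the left},\qquad \Bigl(\frac{x-s}2+u\Bigr)^2-D+\eta\ \text{ on the right}.\]
So the graphs of $p$ and $\ell$ cross twice on the left if $D<0$, touch on the left if $D=0$, and cross twice on the right if $D>0$. They have no other common points. Two graphs of the same kind cross once on each side.

For a large $R$, restrict the left graphs to $(-\infty,R]$. Restrict the right graphs to $[-R,\infty)$ and translate them to start at $x=R+1$. Join corresponding ends by segments. At both $x=R$ and $x=R+1$, all curves of points are above all curves of lines. So the segments add at most one crossing to each pair of the same kind, and none to the other pairs. Local perturbations remove any triple points. Every two curves now share between one and three points, and every incidence gives a tangent pair.
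\end{proof}

\paragraph{Remarks.}
The curves in the proof of Theorem~\ref{thm:lower} wind around the ends of earlier curves, and some departure from monotonicity is necessary by~\cite{AK24}. It remains open whether $O(n\log n/\log\log n)$, or at least $n(\log n)^{O(1)}$, is an upper bound for precisely $1$-intersecting families.

\end{document}
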